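# Graphs with no $K_t$ minor are $(5/2+o(1))t$-colourable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hadwiger's conjecture is now known to be false, but true up to a constant factor. The best constant was known to lie between $3/2$ and $30$. We prove that every graph with no $K_t$ minor has chromatic number at most $(5/2+o(1))t$. For such graphs of treewidth $t^{O(1)}$, we prove the same bound for list colouring.

## 1. Introduction

Let $f(t)$ be the largest chromatic number of a graph with no $K_t$ minor. Hadwiger conjectured that $f(t)=t-1$. The bound $O(t\sqrt{\log t})$ of Kostochka and Thomason [Ko, Th] was improved by Norin, Postle and Song [NPS], and then to $O(t\log\log t)$ by Delcourt and Postle [DP]. Nguyen [Ng] extended their argument to show that chromatic number $Ct\log\log(1/\varepsilon)$ forces a $t$-vertex minor of edge density $1-\varepsilon$.

After further progress [LL, Lin], Norin and Steiner [NS] proved that $f(t)=O(t)$, and OpenAI [O2] proved the list version (see also [GX]). Postle and Wood [PW] obtained the constant $200$, improved to $30$ in their revised version.

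In the other direction, OpenAI [O1] disproved Hadwiger's conjecture. Ryan's refinement of the construction gives $f(t)\ge(3/2-o(1))t$ for infinitely many $t$ (see [PW, §1.1]). Determining the best constant is the natural replacement for the conjecture.

**Theorem 1.** *Every graph with no $K_t$ minor has chromatic number at most $(5/2+o(1))t$.*

Thus $3/2\le\limsup f(t)/t\le5/2$. For comparison, the Reed–Seymour bound [RS] on the *fractional* chromatic number is $2(t-1)$.

**Theorem 2.** *For every fixed $K$, every graph with no $K_t$ minor and treewidth at most $t^K$ is $(5/2+o(1))t$-choosable.*

The constant in Theorem 2 cannot be less than $2$, by Steiner's examples [S1], which have treewidth $O(t)$. Steiner [S2] also proved that graphs with no odd $K_t$ minor are $2f(t)$-colourable, so these are now $(5+o(1))t$-colourable.

Our results are asymptotic and give nothing new for small $t$. The proofs do not use any earlier linear bound.

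**Outline.** We build a random independent set one vertex at a time, so that every vertex is included with probability about $2/(5t)$ or more, and no single choice is predictable (Sections 3–5). This adapts the "eggs" and parity arguments of Reed and Seymour. The idea of rounding a version of their theorem appears in [NS]. Unpredictability lets us round with no asymptotic loss on graphs of polynomial order (Section 6). We then pass, again with no asymptotic loss, to polynomial treewidth (Section 7) and to all graphs (Section 8).

## 2. Preliminaries

Throughout, $t$ is large in terms of all quantities described as fixed, and estimates are uniform over the graphs considered. A probability is *negligible* if it is smaller than every fixed negative power of $t$. An event holds *with overwhelming probability* (w.o.p.) if its complement is negligible. Put
$$D=t\log t,\qquad a=\exp\sqrt{\log t},\qquad h=t/a .$$
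So $a$ exceeds every fixed power of $\log t$, while $a^{O(1)}=t^{o(1)}$. For a vertex set $U$, $N(U)$ is the set of its neighbours outside $U$.

We use three results about a $K_t$-minor-free graph $H$.

**(T1)** [Ko, Th] $H$ has average degree less than $D$. Hence it has an acyclic orientation with out-degrees at most $D$. Out-neighbours always refer to such an orientation.

**(T2)** [AST] If $H$ has $n$ vertices, deleting at most $t^{3/2}\sqrt n$ of them leaves components of order at most $2n/3$. By recursion, deleting $O(t^{3/2}n/\sqrt b)$ vertices leaves components of order at most $b$.

**(T3)** (The grid theorem [CC] and the flat wall theorem [KTW].) There is an absolute constant $c$ as follows. If $H_0\subseteq H$ has treewidth at least $(tr)^c$, then there are a set $A$ of at most $12288t^{24}$ vertices, an $r$-wall $W$ in $H_0-A$, a separation $(P,Q)$ of $H-A$, and a set $Q_0$ with $P\cap Q\subseteq Q_0\subseteq Q$, such that:

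- $V(W)\subseteq Q$, and $P\cap Q$ lies on the outer cycle of $W$ and contains its pegs (the degree-two vertices of the unsubdivided wall);
- $H[Q_0]$ can be drawn in a disc with $P\cap Q$ on the boundary;
- each component of $H[Q\setminus Q_0]$ has at most three neighbours in $H-A$.

Here $Q_0$ is the vertex set of the planar reduction in [KTW].

### Rooted pairs

Disjoint sets $U,Z\subseteq V(G)$ form a *rooted pair* $(U,Z)$ if $G[U\cup Z]$ has no $K_t$ minor even after $Z$ is made a clique. Then $|Z|<t$, and the pair stays rooted when either set shrinks. Write $d_Z(v)=|N(v)\cap Z|$.

A connected set *links* two vertices if it is adjacent to both. If $G$ is $K_t$-minor-free and the pairs of $Z$ are linked by disjoint sets avoiding $U\cup Z$, then $(U,Z)$ is rooted.

**Lemma 3.** *Let $G$ be $K_t$-minor-free and $S\subseteq V(G)$. Any family of more than $|S|^2$ disjoint connected sets in $G-S$ has a member $U$ with $(U,N(U)\cap S)$ rooted.*

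*Proof.* Go through the sets, using each to link a new pair of $S$. Let $U$ be the first set for which this is impossible. ∎

### Samplers and moves

A *procedure* is a finite random experiment, revealed in steps. Each step *picks* at most one vertex, never one picked before. Let $q_j(v)$ be the probability that step $j$ picks $v$, given the earlier steps. The *exposure* of $v$ is the random variable $\sum_jq_j(v)$. Its expectation is the probability that $v$ is picked, called the *marginal* of $v$.

A *$\sigma$-sampler* is a procedure whose exposures are always at most $\sigma$, and which finally declares some picks *spoiled*, so that the unspoiled picks form an independent set and
$$\Pr(v\text{ is spoiled})\le\sigma\Pr(v\text{ is picked})\quad\text{for every }v.$$
Marginals can be lowered at will by ignoring picks independently at random.

**Proposition 4.** *Fix $K,m\ge1$ and $0\le\lambda<1$. If $(V,Z)$ is rooted and $|V|\le t^K$, then $G[V]$ has a $(\log t)^{-m}$-sampler with marginals $\lambda/(5t/2-d_Z(v))$.*

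The sampler is assembled from moves. Given a graph with vertex weights $w$ and vertex sets $N_1,\dots,N_k$, a *move* is a procedure with exposures at most $t^{-0.09}$ that picks an independent set $Y$ and then outputs a nonempty connected set $X\supseteq Y$, with
$$\mathbb E\,w(X)\le(5/2+o(1))\,\mathbb E\,w(Y).\tag{1}$$
It must be of one of two kinds:

- a *birth*, in which $X$ always meets every $N_i$;
- an *extension*, in which, for one fixed $i$, the set $X$ always meets $N_i$ and $Y$ never does.

## 3. Moves in dense graphs

**Lemma 5.** *Let $\eta=t^{-o(1)}$ with $\eta\le1/a$. Let $A$ be a graph on $n$ vertices, $\eta t\le n\le t/\eta$, with weights in $[\eta,1]$ taking at most $1/\eta$ values. Let $M_1,\dots,M_k\subseteq V(A)$ with $k\le t$. Suppose that:*

- *each $M_i$, and the set $T$ of vertices of weight $1$, has at least $\eta n$ elements;*
- *every set $S$ sends at least $\eta n\min(|S|,n-|S|)$ edges to its complement.*

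*Then there is a move for $M_1,\dots,M_k$. If it is a birth, then always $w(X)\ge1$.*

*Proof.* Put $\rho=\lceil\eta^{-3}\rceil$, $b=\rho^{10}$ and $\theta=\eta^5$. Define the *gain*
$$g(X,Y^*)=\tfrac52w(Y^*)-w(X).$$
We shall construct a random pair $Y^*\subseteq X$ of nonnegative gain, with the structure required of a birth or an extension. We shall pick all but an $o(1)$ fraction of the expected weight of $Y^*$. This gives (1). Note that $w(Y^*)\ge\eta$.

**Picking from a random sequence.** Call a random sequence of at most $2\rho$ vertices *$\beta$-spread* if, for all $j$, it begins with any given $j$ terms with probability at most $t^\beta(b/n)^j$. Reveal it term by term. A term is *forced* if its conditional probability, given the earlier terms, exceeds $t^{-0.1}$. Picking only unforced terms creates exposure at most $2\rho t^{-0.1}$. We use at most two sequences in a move, so the exposure bound will hold.

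Except with probability $2\rho/b$, every term has conditional probability at least $1/(bn)$. In that case, if $f$ of the first $j$ terms are forced, then
$$(bn)^{-j}(bn\,t^{-0.1})^f\le t^\beta(b/n)^j,\qquad\text{so}\qquad 0.9f\le\beta+o(1)j.$$
For $\beta=0$ this gives $f\le o(1)j$. For $\beta=1.1$ it gives $f\le\max(1,o(1)j)$. Partial summation yields the following.

> **(F)** Suppose the weights along the sequence are nonincreasing, with expected sum $\bar w$. If $\beta=0$, the forced terms have expected weight $o(\bar w+\eta)$. If $\beta=1.1$, the same holds for the forced terms other than the first.

**Samples.** Let $R$ consist of $\rho$ independent uniform vertices, and let $R^-$ consist of the first $\rho-1$. After conditioning on an event of probability at least $\theta/4$, any subset of $R$ or $R^-$, listed by nonincreasing weight, is $0$-spread. So (F) lets us pick almost all of it.

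With probability $1-o(1)$, the set $R^-$ is connected and dominating, and then so is $R$. To see this, start with the first vertex, which dominates at least $\eta n$ vertices. Add each later vertex if it is already dominated. If $u$ vertices are undominated, the next step reduces $u$ by at least $\eta^2u$ in expectation. Finally, $n(1-\eta^2)^{\rho-2}=o(1)$.

An *$i$-pair* is a pair $Y\subseteq X$ of nonnegative gain, where $X$ is connected and meets $M_i$, and $Y$ is independent and avoids $M_i$. If for some $i$ the sample $R$ contains an $i$-pair with probability at least $1/10$, we condition on this and obtain an extension. Assume otherwise.

Call a set *$i$-good* if it is connected, dominating, meets $M_i$ and contains no $i$-pair. For each $i$, each of $R$ and $R^-$ is $i$-good with probability at least $0.8$.

**Paths.** Give the $j$th vertex of $A$ length $1+2^{-j}$. A path in $A[R]$ is *canonical* if it has least total length among the paths of $A[R]$ with the same ends. Canonical paths are induced and determined by their ends. Their subpaths are canonical, also within any subset of $R$ containing them.

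For a path $P=p_1\dots p_m$, let $w_1(P)$ and $w_2(P)$ be the total weights in odd and even positions. Put $s(P)=w_1(P)-w_2(P)$. If $Y$ is the set of vertices in odd positions, then
$$g(P,Y)=\tfrac32w_1(P)-w_2(P)=s(P)+\tfrac12w_1(P).$$
Call $P$ *strong* if $m\ge3$ is odd, $s(P)\ge1$ and $g(P,Y)\ge5/3$. Every path with $m$ odd and $s(P)\ge10/9$ is strong.

**Case 1: $R$ contains a strong canonical path with probability at least $\theta$.** Let $s^*$ be largest such that, with probability at least $\theta$, there is such a path with $s(P)\ge s^*$.

A *twin* of a vertex $y$ of an induced path is a vertex of the same weight whose substitution for $y$ gives an induced path. We allow $y$ itself. The set of twins is determined by $w(y)$ and the two subpaths on either side of $y$. Given the other $\rho-1$ sampled vertices, there are at most $\rho^4/\eta$ possibilities for these data on a canonical path. Hence the probability that some vertex of some canonical path has fewer than $n/\rho^9$ twins is at most $\rho^5\eta^{-1}\rho^{-9}\le\theta/2$.

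Condition on the existence of a strong canonical path $P$ with $s(P)\ge s^*$, all of whose vertices have at least $n/\rho^9$ twins, and choose one. List its set $Y$ of odd-position vertices as $y_1,y_2,\dots$ by nonincreasing weight. Independently choose a uniform twin $y_j'$ of each $y_j$. The set $X_0=P\cup\{y_1',y_2'\}$ is connected, has weight at least $1$, and satisfies
$$g(X_0,Y)\ge1-\tfrac12\big(w(y_1)+w(y_2)\big)\ge0 .$$
If $X_0$ misses each $M_i$ with probability less than $t^{-1.1}$, we condition on its meeting all of them and obtain a birth.

Otherwise condition on $X_0$ missing some $M_i$ for which this has probability at least $t^{-1.1}$. The sequence $y_1,y_1',y_2,y_2',\dots$ is now $1.1$-spread. Reveal it, picking every unforced $y_j$. If the first forced term is some $y_j$, also pick $y_j'$, provided it is unforced and outside $M_i$.

If the first forced term is $y_j$, obtain $P^*$ from $P$ by substituting $y_j'$ for $y_j$. Otherwise let $P^*=P$. Let $Y^*$ be the set of odd-position vertices of $P^*$ outside $M_i$. All picks lie in $Y^*$, and its unpicked members are forced terms other than the first. Also $w(Y^*)\ge\frac23w(Y)$. By (F), we have picked almost all of $Y^*$.

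If $P^*$ meets $M_i$, it does so at the substituted vertex $y_j'$, and $j\ge3$. Then $w_1(P)\ge3w(y_j)$, so
$$g(P^*,Y^*)\ge1+\tfrac32w(y_j)-\tfrac52w(y_j)\ge0,$$
and we output $P^*$.

If $P^*$ misses $M_i$, then $g(P^*,Y^*)\ge\max(s^*,5/3)$, and we spend this gain on a connection to $M_i$. Take a fresh sample $R$, conditioned to be $i$-good, to avoid $P^*$, and to have no strong canonical path with $s>s^*$. This event has probability at least $1/2$.

Let $Q=q_1\dots q_m$ be a least-length path in $A[R]$ from $N(Y^*)$ to $M_i$, and put $Y_Q=\{q_j:j\text{ even},\,j<m\}$. Then $Y^*\cup Y_Q$ is independent and avoids $M_i$.

- If $m$ is odd, then $g(Q,Y_Q)\ge-s(Q)\ge-\max(s^*,10/9)$.
- If $m$ is even, then $Q$ with its odd-position vertices is not an $i$-pair, so $\frac32w_1(Q)<w_2(Q)$. Therefore
$$g(Q,Y_Q)=\tfrac32w_2(Q)-w_1(Q)-\tfrac52w(q_m)\ge\tfrac56w_2(Q)-\tfrac52w(q_m)\ge-\tfrac53 .$$

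So $(P^*\cup Q,\,Y^*\cup Y_Q)$ is an $i$-pair. Picking from $Y_Q$ by (F) completes an extension.

**Case 2: $R$ contains a strong canonical path with probability less than $\theta$.** Call $y\in T$ *tame* if this probability is at most $1/10$ given that $y$ is the last sampled vertex. At most $10\theta n$ vertices of $T$ are not tame.

By convexity there are at least $\eta^4n^3$ walks $yuy'$ with $y,y'\in T$. Fewer than $\theta n^3$ are induced paths, since if the first three sampled vertices form one, then the canonical $y$–$y'$ path is strong. At most $n^2$ have $y=y'$. Hence there are at least $\eta^4n^2/4$ ordered pairs of adjacent tame vertices.

Choose such a pair $(y,y')$ uniformly. If it misses each $M_i$ with probability less than $t^{-1.1}$, condition on its meeting all of them. Then $X=\{y,y'\}$ and $Y^*=\{y\}$ give a birth.

Otherwise condition on its missing a suitable $M_i$, so that $y,y'$ is $1.1$-spread. With probability $1-o(1)$ some term is unforced. Pick the first such term and call it $z$. If there is none, put $z=y$ without picking it.

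Take a fresh sample with last vertex $z$, conditioned on $R^-$ being $i$-good and $R$ having no strong canonical path. This has probability at least $0.7$. Let $Q=q_1\dots q_m$ be a least-length path in $A[R]$ from $z=q_1$ to $M_i$.

- If $m$ is even, let $Y^*$ be the set of odd-position vertices. Then $g(Q,Y^*)\ge\frac32-s(q_2\dots q_m)>0$.
- If $m$ is odd, then $w_1(Q)-1<w_2(Q)+\frac19$. Since $q_2\dots q_m$ yields no $i$-pair, also $\frac32w_2(Q)<w_1(Q)-1$. So $w_2(Q)<\frac29$ and $w_1(Q)<\frac43$. Hence $Y^*=\{z\}$ has $g(Q,Y^*)>0$.

Picking from $Y^*\setminus\{z\}$ by (F) completes an extension. ∎

## 4. Moves in weighted expanders

In this section the graph is $K_t$-minor-free. Its vertex weights are positive, take $O(\log t)$ values, and have total at most $t^{O(1)}$ times their minimum. They are also *banded*: the vertices fall into bands, weights within a band differ by a factor $a^{O(1)}$, and weights in different bands differ by a factor at least $a^{200}$.

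Give each edge $uv$ weight $\min(w(u),w(v))$. By (T1), the edges inside any set $S$ weigh at most $Dw(S)$.

A set $C$ with $|C|\ge2$ is an *$h'$-expander* if, for every $S\subseteq C$, the edges between $S$ and $C\setminus S$ weigh at least $h'\min(w(S),w(C\setminus S))$. We work inside $G[C]$ and write $\omega=w(C)$. Let $\operatorname{vol}(F)$ be the sum, over $v\in F$, of the weights of the edges at $v$.

The following standard facts hold for $h'\ge h/4$.

**(E1)** *Every vertex has $w(v)\le\omega/2$ and $w(N(v))\ge\operatorname{vol}(v)\ge h'w(v)$.* The first claim holds because the edges at $v$ weigh at most $w(C\setminus\{v\})$. The second follows by expansion.

**(E2)** *The diameter is less than $a^2$.* If a ball $B_j$ of radius $j$ has weight at most $\omega/2$, the edges leaving it lie inside $B_{j+1}\setminus B_{j-1}$. Hence $w(B_{j+1})\ge(1+h'/D)w(B_{j-1})$. So balls of radius $O(a\log^2t)$ have more than half the weight.

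**(E3)** *If $\operatorname{vol}(F)\le h'\omega/10$, then $C\setminus F$ contains an $h'/2$-expander $C'$ with $w(C\setminus C')\le2\operatorname{vol}(F)/h'$.*

Indeed, start with $F'=F$. While $C\setminus F'$ has a cut violating $h'/2$-expansion, move its lighter side into $F'$. We claim that always $w(F')\le2\operatorname{vol}(F)/h'\le\omega/5$. This holds initially by (E1). After a step, $w(F')\le3\omega/5$, and the edges leaving $F'$ weigh less than $\operatorname{vol}(F)+h'w(F')/2\le2h'\omega/5$. Expansion forces $w(F')\le\omega/2$, and then gives the claim.

**(E4)** *Any at most $t^2$ subsets of $C$, each of weight at least $\delta\omega$, can be met by $a/\delta$ vertices.* Choose the vertices at random in proportion to weight.

The next proof builds branch sets from short paths, in the spirit of [PRS].

**Lemma 6.** *Let $C$ be an $h/2$-expander with maximum weight $1$. Suppose the set $T$ of vertices of weight $1$ has $|T|\ge\omega/(2a)$, and $w(N(v))\le\Delta:=ta^{10}$ for all $v$. Then $\omega<ta^{99}$.*

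*Proof.* Suppose not. Put $p=a^{-30}$ and $m=\lceil t\log^2t\rceil$. Form disjoint groups $S_1,\dots,S_m$, with union $S$, by independently placing each vertex of $T$ in $S_j$ with probability $p/m$. By Chernoff bounds we may assume that $|S_j|=(1+o(1))p|T|/m$, and that every vertex has at most $2p\Delta$ neighbours in $S$ and at most $\log t$ in each $S_j$.

We build $\lfloor m/2\rfloor$ disjoint connected sets. Each contains at least three quarters of its own group $S_j$, contains no other vertex of $S$, and has at most $2a^2(|S_j|+a^4/p)$ vertices.

Let $F$ be the union of $S$ and the sets built so far. Then $|F|\le a^3p\omega$. By (E3), $C\setminus F$ contains an $h/4$-expander $C'$ with $w(C\setminus C')\le4a^{-16}\omega$. Call $u\in S$ *live* if $w(N(u)\cap C')\ge h/4$. By (E1), the number of non-live vertices is at most
$$\frac{2p\Delta\cdot4a^{-16}\omega}{h/4}=o(|S|).$$
Call a group live if at least three quarters of it is live. All but $o(m)$ groups are live.

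An earlier set whose group $S_i$ is live contains at least $|S_i|/2$ live vertices. So its neighbourhood in $C'$ weighs at least $|S_i|h/(8\log t)\ge p\omega/a^3$. By (E4), some $a^4/p$ vertices of $C'$ meet all these neighbourhoods. Using (E2), join them through $C'$ to the live vertices of an unused live group. This is the next set.

Each set is adjacent to all but $o(m)$ earlier ones. We obtain a minor of average degree $(1/2-o(1))m>D$, contrary to (T1). ∎

For a set $C$ of total weight $\omega$ and maximum weight $W$, call $C$ *large* if $\omega>ta^{100}W$, and *small* otherwise. Put $\mu(C)=\omega/a^6$ if $C$ is large, and $\mu(C)=\omega/a^{100}$ if it is small. The vertices of $C$ in its highest band are *heavy*, and the others are *light*. A small set has at most $t^{1+o(1)}$ heavy vertices.

**Lemma 7.** *Let $C$ be an $h$-expander whose vertices of maximum weight have total weight at least $\omega/a$. Let $N_1,\dots,N_k\subseteq C$, with $k<t$, each have weight at least $\mu(C)/a$. Then $G[C]$ has a move for these sets. If it is a birth, then $\mathbb E\,w(X)\ge\mu(C)/t$. If it is an extension, then $C$ is small and $X$ contains a heavy vertex.*

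*Proof.* Scale so that $W=1$.

**Suppose $C$ is large.** Let $H=\{v:w(N(v))>ta^{10}\}$. By (E3) and Lemma 6, $\operatorname{vol}(H)>h\omega/(10a)$.

Greedily choose *centres* in $H$, as long as one can add weight at least $ta^9$ to the union $B$ of their neighbourhoods. There are at most $\omega/(ta^9)$ centres. At the end, for every $v\in H$, at least half of $w(N(v))$ comes from in-neighbours in $B$. So $\operatorname{vol}(H)\le2Dw(B)$, and $w(B)\ge\omega/a^3$.

By (E2) and (E4), some connected set $X_0$ contains the centres, meets every $N_i$, and has at most $a^2(\omega/(ta^9)+a^8)\le\omega/(ta^6)$ vertices.

Go through $B$, taking out-neighbours first. Mark each vertex with probability $1/(ta)$, and pick it if it is marked and none of its out-neighbours is. The picked set $Y$ is independent, and $\mathbb E\,w(Y)\ge\omega/(2ta^4)$. So $X=X_0\cup Y$ gives a birth.

**Suppose $C$ is small.** By (E1), $\omega\ge h$. So there are $t^{1\pm o(1)}$ heavy vertices, and at least $h/a$ have weight $1$.

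For a light vertex $x$, let $K_x$ be the set of heavy vertices reachable from $x$ by a path of length at most $a^3$ whose other vertices are light. We claim that $|K_x|\ge h/(2a)$.

Suppose not, and let $B_j$ be the ball of radius $j<a^3$ about $x$ in the light subgraph. The edges leaving $B_j$ weigh at least $hw(B_j)/a$, since its complement weighs at least $\omega/a$. Those going to heavy vertices weigh at most $hw(B_j)/(2a)$. As in (E2),
$$w(B_{j+1})\ge\big(1+h/(2aD)\big)w(B_{j-1}).$$
Over $a^3$ steps this gives superpolynomial growth, which is impossible.

Define a graph $A$ on the heavy vertices. Two are adjacent if they are joined by a path of length at most $3a^3$ whose interior, possibly empty, is light. We check the expansion hypothesis of Lemma 5.

Given a partition $(S_1,S_2)$ of $V(A)$, put each light $x$ on a side containing at least half of $K_x$. The crossing edges of $G[C]$ weigh at least $t^{1-o(1)}\min(|S_1|,|S_2|)$.

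- If an edge $xy$ between light vertices crosses, with $x$ on side 1, then $K_x\cap S_1$ is complete to $K_y\cap S_2$ in $A$. This alone gives $t^{2-o(1)}$ crossing edges.
- A crossing edge between heavy vertices weighs at most $1$ and is an edge of $A$.
- A heavy vertex with crossing edges to light vertices contributes weight at most $\omega\le t^{1+o(1)}$ through them. It is incident with at least $h/(4a)$ crossing edges of $A$.

So $A$ has at least $t^{1-o(1)}\min(|S_1|,|S_2|)$ crossing edges.

If at least half the weight of $N_i$ is heavy, put $M_i=N_i\cap V(A)$. For the other $i$, use (E4) to choose light vertices $x_i\in N_i$, with at most $a^{103}$ distinct vertices in all. Put $M_i=(N_i\cap V(A))\cup K_{x_i}$. Lemma 5 now applies with $\eta=a^{-O(1)}$.

Enlarge its output $X$ by the light paths representing a spanning tree of $A[X]$. Also add a light path to each $x_i$ for which $X$ meets $K_{x_i}$. This adds at most $3a^3|X|+a^{106}$ light vertices, of total weight $o(w(X))$. We obtain a move in $G[C]$. For a birth, $w(X)\ge1\ge\mu(C)/t$. ∎

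## 5. Proof of Proposition 4

We may assume that $Z$ is a clique. The proposition is trivial for $\lambda=0$. It suffices to show that if it holds for $\lambda$ and all $m$, then it holds for $(1+\lambda)/2$ and all $m$. Put
$$\sigma=(\log t)^{-m},\qquad p(v)=\frac1{5t/2-d_Z(v)},\qquad x(v)=d_Z(v)p(v)\le\tfrac23 .$$

Fix a small $\varepsilon>0$. For every nonzero weighting $w\ge0$ we construct a procedure with exposures at most $\sigma$, picked set $I$ and spoiled set $I^\circ$, such that $I\setminus I^\circ$ is independent and
$$\mathbb E\,w(I)\ge\frac{1-O(\varepsilon)}{5t/2}\sum_vw(v)\big(1+\lambda x(v)\big),\qquad \mathbb E\,w(I^\circ)=o\big(\sigma w(V)/t\big).\tag{2}$$

This suffices. We have $1+\lambda x\ge(1-\frac25(1-\lambda))(1+x)$ and $1+x=\frac52tp$. So for small $\varepsilon$, convex separation gives a mixture of these procedures with
$$\Pr(v\in I)-\sigma^{-1}\Pr(v\in I^\circ)\ge\tfrac{1+\lambda}2\,p(v)\quad\text{for all }v.$$
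Lowering its marginals gives the required sampler.

To prove (2), scale the maximum weight to $1$, raise all weights to at least $t^{-K-2}$, and round them up to powers of $1+\varepsilon$. The error terms in (2) absorb these changes. Classify the vertices by $\lfloor\log(1/w(v))/(200\log a)\rfloor$ modulo $\lceil1/\varepsilon\rceil$. The lightest class $V_0$ has weight at most $\varepsilon w(V)$, and the weights on $V\setminus V_0$ are banded.

### The process

We build disjoint connected sets called *eggs*, each containing some picked vertices.

To start, take each $z\in Z$ in turn and run an independent $(\sigma/\log t)$-sampler with marginals $\lambda p$. Pick those of its picks that are adjacent to $z$ and not already picked. With $z$ they form an egg. Discard the unpicked vertices of $V_0$.

The remaining vertices are kept partitioned into *parts*. Each part has a list of *active* eggs and a list of *frozen* eggs. Initially there is one part, for which all eggs are active. While there is a nonempty part $C$, apply the first applicable rule.

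1. If $|C|=1$, pick its vertex and make it an egg.
2. If $C$ is not an $h$-expander, split it along a violating cut, and call the crossing edges *cut*. Both sides inherit the lists.
3. If the vertices of maximum weight in $C$ weigh less than $w(C)/a$ in total, discard them.
4. If an active egg $E$ has $w(N(E)\cap C)<\mu(C)/a$, *retire* it from the list of $C$. Record the pairs $(v,E)$ with $v\in N(E)\cap C$.
5. Apply Lemma 7 to the sets $N_i=N(E_i)\cap C$, where the $E_i$ are the active eggs, and remove $X$ from $C$. For a birth, $X$ becomes a new active egg. For an extension, add $X$ to $E_i$. If $E_i$ has now been extended at least $t^{0.01}$ times in $C$ and the parts from which $C$ descends, move it to the frozen list.

The process terminates. The active eggs of a part are pairwise adjacent, so there are fewer than $t$ of them.

Along any chain of parts there are $O(\log t)$ values of the maximum weight. For each value there are at most $t^{1+o(1)}$ extensions, since each uses a heavy vertex of a small part. So every part has $o(t)$ frozen eggs.

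### Accounting

Each vertex is on the lighter side of $O(\log t)$ splits. So the cut edges weigh $O(h\,w(V)\log t)$.

For each weight value, Rule 3 discards vertices of that weight from disjoint parts. So the total discarded weight, including $V_0$, is at most $(\varepsilon+o(1))w(V)$.

For retirements, consider the potential $\sum_C\mu(C)\cdot\#\{\text{active eggs of }C\}$. It starts at most $tw(V)$, and can increase in only three ways:

- at a split, by at most $t$ times the weight of the lighter side;
- when the maximum weight of a part $C$ drops, by at most $tw(C)$;
- at a birth, by at most $\mu(C)\le t\,\mathbb E\,w(X)$.

The expected total increase is $O(tw(V)\log t)$. A retirement lowers the potential by $\mu(C)$. Hence the sum of $w(v)$ over recorded pairs $(v,E)$ has expectation $O(h\,w(V)\log t)$.

Let $\alpha_0$ and $\alpha_1$ be the expected weights picked at the start and afterwards. By (1),
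$$(1-\varepsilon-o(1))\,w(V)\le\alpha_0+(5/2+o(1))\alpha_1 .$$
A vertex $v$ is picked at the start with probability at least $1-e^{-\lambda x(v)}\ge\frac23\lambda x(v)$. Adding $\frac32\alpha_0$ to both sides gives
$$\tfrac52(\alpha_0+\alpha_1)\ge(1-O(\varepsilon))\sum_vw(v)\big(1+\lambda x(v)\big).\tag{3}$$

### Extracting one colour

Let $k=\lceil(1+2\varepsilon)t\rceil$. Just before an egg is created, give it a uniform colour in $\{1,\dots,k\}$ not used by the active or frozen eggs of its part. An initial egg avoids the colours of the earlier initial eggs.

There are always at least $\varepsilon t$ choices, and colours do not affect the process. So, given the uncoloured process, two distinct eggs have equal colours with probability at most $1/(\varepsilon t)$.

Spoil the initial picks that were spoiled by their own samplers. Their expected weight is at most $\sigma w(V)/\log t$. The remaining picks within each egg are independent.

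Suppose adjacent picks $u,v$ lie in distinct eggs of the same colour, and $u$, in the egg $E$, was picked first. If $uv$ is cut, spoil its lighter end. Otherwise $E$ was once listed for the part containing $v$, and must have been retired from it. So $(v,E)$ was recorded, and we spoil $v$. By the accounting above, the total expected spoiled weight is
$$O\big(\sigma/\log t+(\log t)/a\big)\,w(V)=o(\sigma w(V)).\tag{4}$$

The final procedure chooses a uniform colour $c$, runs the process, and keeps the picks made for eggs of colour $c$. It stops keeping picks of $v$ once the exposure of $v$ exceeds $\sigma/2$. In Rule 1 we reveal the colour in the same step as the pick, so that step creates exposure at most $1/(\varepsilon t)$. Every step therefore creates exposure at most $\sigma/2$, and all exposures are at most $\sigma$.

It remains to check that stopping costs little. Suppose the process picks $v$ for an egg $E$, and $c$ is the colour of $E$. Earlier steps for $E$ exposed $v$ by at most
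$$\sigma/\log t+(t^{0.01}+2)t^{-0.09}\le\sigma/4 .$$
Let $\Sigma(v)$ be the exposure of $v$ in the uncoloured process, so $\mathbb E\,\Sigma(v)\le1$. Given that process, the other eggs of colour $c$ contribute at most $\Sigma(v)/(\varepsilon t)$ in expectation. By Markov's inequality,
$$\Pr(v\in I)\ge\frac1k\left(\Pr(\text{the process picks }v)-\frac4{\varepsilon t\sigma}\right).$$
With (3) and (4), this proves (2). ∎

## 6. Rounding

The coupling below is a form of the "soft local times" of Popov and Teixeira [PT].

**Lemma 8.** *Fix $K$ and $\varepsilon,\gamma\in(0,1]$. Let $(V,Z)$ be rooted, with $|V|\le t^K$. Let $L$ be lists with $|L(v)|\ge(1+\varepsilon)\gamma(5t/2-d_Z(v))$. If $U$ contains each vertex of $V$ independently with probability $\gamma$, then w.o.p. $G[U]$ is $L$-colourable.*

*Proof.* Assume that all lists have size at most $6t$. Put $\sigma=(\log t)^{-6}$ and $m=\lceil\log^2t\rceil$. Take the $\sigma$-sampler of Proposition 4 with $\lambda=1-\varepsilon/10$, and let $p(v)$ be its marginals.

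By a random partition, split the colours into palettes $P_0,\dots,P_m$ such that, for every $v$,
$$|L(v)\cap P_0|=\Omega(t),\qquad |L(v)\cap P_i|\ge(1-\varepsilon/5)|L(v)|/m\quad(i\ge1).$$
Split $U$ uniformly at random into $U_1,\dots,U_m$.

Fix $i\ge1$, and define $\tau$ by $1-e^{-\tau}=\gamma/m$. Give each vertex an independent rate-one Poisson process on $[0,\infty)$. Couple these so that $U_i$ is the set of vertices having a point in $[0,\tau]$. Give each vertex a pointer, initially at $0$.

Run the sampler once for each colour $c\in P_i$, implementing a step with pick probabilities $q(v)$ as a race:

- If $c\in L(v)$, the pointer of $v$ advances at speed $q(v)$, and $v$ finishes when it reaches its next Poisson point.
- Every other vertex $v$ uses a fresh exponential clock of rate $q(v)$.
- The outcome "no pick" uses a fresh clock of rate $1-\sum_vq(v)$.

The first finisher determines the pick, and all pointers stop there. The rest of the step is drawn from its conditional distribution.

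By memorylessness, the runs are independent copies of the sampler. The durations of the races are independent mean-one exponentials, independent of the runs. So the advances $\xi_c$ of the pointer of $v$, for $c\in L(v)\cap P_i$, are independent and nonnegative, with
$$\mathbb E\,\xi_c=p(v),\qquad\mathbb E\,\xi_c^2\le2\sigma p(v).$$
Their sum has mean $\nu\ge(1+\varepsilon/3)\tau$. The lower-tail inequality for nonnegative variables, which follows from $e^{-y}\le1-y+y^2/2$, gives
$$\Pr\Big(\sum_c\xi_c\le\tau\Big)\le\exp\Big(-\frac{(\nu-\tau)^2}{4\sigma\nu}\Big)=\exp(-\Omega(\log^4t)).$$

Thus w.o.p. every pointer passes $\tau$. Every $v\in U_i$ is then picked in the run of some colour in $L(v)\cap P_i$. Give it such a colour, unless it is spoiled in that run. This is a proper partial colouring.

Let $B$ be the out-neighbourhood of a vertex. In one run, the total exposure of $B$ is at most $\sigma D$. So the number $N$ of picks in $B$ satisfies $\mathbb E\,e^N\le e^{(e-1)\sigma D}$, and w.o.p. $N\le3\sigma D$ in every run.

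For each run, count the spoiled vertices of $B$ whose lists contain its colour. These counts are independent, and their sum has mean $O(\sigma D)$. Truncating them at $3\sigma D$ and applying a Chernoff bound, the sum is w.o.p. at most $\sigma D\log^2t$.

Summing over $i$, every vertex has $O(t/\log t)$ uncoloured out-neighbours in $U$. We finish greedily with $P_0$. ∎

## 7. Polynomial treewidth

Theorem 2 is the case $Z=\varnothing$ of the following.

**Theorem 9.** *Fix $K$ and $0<\varepsilon<1$. Let $(V,Z)$ be rooted, and let $G[V]$ have treewidth at most $t^K$. If $|L(v)|\ge(5/2+\varepsilon)t-d_Z(v)$ for every $v\in V$, then $G[V]$ is $L$-colourable.*

*Proof.* Take a counterexample with $|V|$ minimum. Assume that $V(G)=V\cup Z$, that $Z$ is a clique, and that all lists have size at most $4t$. Then:

> $(*)$ No nonempty proper subset $U$ of $V$ has $(U,N(U))$ rooted.

Otherwise, by minimality, we could colour $V\setminus U$ and then $U$. In particular, $G[V]$ is connected. Fix a rooted tree decomposition of $G$ with bags of size at most $\tau=t^K+t$.

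**Cutting into pieces.** We claim the following. Let $U\subseteq V$ be connected, with $|N(U)|\le2\tau$. Then there is a nonempty $B\subseteq U$ of size $t^{O(1)}$ such that every component $U'$ of $G[U\setminus B]$ has $|N(U')|\le2\tau$, and $(U',N(U')\setminus B)$ is rooted.

Repeat the following while possible. Choose a lowest node such that the undeleted vertices of $U$ in bags at or below it contain a connected set linking a new pair of $N(U)$. Use that set to link the pair. Mark the node, and delete all vertices of $U$ in bags at or below it.

Next mark one bag containing each vertex of $N(U)$, and one bag meeting $U$. Close the set of marked nodes under lowest common ancestors. Let $B$ consist of the vertices of $U$ in marked bags.

There are $O(\tau^2)$ marked nodes, and each component of the unmarked nodes is adjacent to at most two of them. So $|B|=t^{O(1)}$ and $|N(U')|\le2\tau$.

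Each component $U'$ was either never deleted, or was deleted in one step while lying in the subtree of one child of the chosen node. In either case, all pairs of $N(U')\setminus B$ had already been linked by disjoint sets avoiding $U'$. This proves the claim.

By Lemma 3 and $(*)$, $G[U\setminus B]$ has at most $|B\cup N(U)|^2$ components. Applying the claim recursively from $U=V$ gives a rooted tree of maximum degree $t^{O(1)}$. Each node $x$ has a set $U_x$ and a *piece* $B_x\subseteq U_x$. Its children correspond to the components of $G[U_x\setminus B_x]$.

Fix an integer $r$ that is large in terms of $\varepsilon$. Add a path of $2r^3$ nodes above the root, with $U_x=V$ and $B_x=\varnothing$. Let $\ell(x)$ be the depth of $x$, and let $Z_x$ be $N(U_x)$ minus the piece of the parent of $x$, if any. Then $(U_x,Z_x)$ is rooted.

The *window* $W_x$ is the union of the pieces at $x$ and at its descendants at most $r-2$ levels below. It has size $t^{O(1)}$.

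**A random colouring.** Each vertex lies in $r-1$ windows, and chooses one of them uniformly and independently. Let $V_x$ be the set of vertices choosing $W_x$.

Independently, each colour has a *label* in $\mathbb Z_r$ at each node. It is uniform at the top. From parent to child it is kept with probability $\theta=1-r^{-2}$, and otherwise resampled uniformly.

A colour is *assigned* to $x$ if its label equals $\ell(x)\bmod r$ at $x$ and at the $r$ nearest ancestors of $x$. If a colour is assigned both to $x$ and to a proper ancestor $y$, then $y$ is at least $r$ levels above $x$.

Process the nodes from the top. For $v\in W_x$, let $L_x(v)$ consist of the colours of $L(v)$ that are assigned to $x$ and not used on $N(v)\cap Z_x$. Colour $G[V_x]$ from $L_x$, by a fixed rule depending only on $V_x$ and $L_x$. If this is impossible, say that $x$ *fails*, and leave $V_x$ uncoloured.

The colouring is proper. Suppose adjacent vertices $u\in V_y$ and $v\in V_x$ have the same colour, with $x\ne y$. The two nodes are comparable, so we may assume that $y$ is at least $r$ levels above $x$. The piece of $u$ is then at least two levels above $x$. So $u\in Z_x$, a contradiction.

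Also, $L_x$ does not depend on the choices made by vertices of $U_x$. Indeed, it involves only the colourings at ancestors $y$ at least $r$ levels above $x$. Their windows avoid $U_x$, and induction applies to their lists $L_y$.

Attach each label transition to its lower node. Attach the choices of the vertices of $B_x$ to the ancestor $r$ levels above $x$. The outcome at $x$ is then determined by the variables attached to $x$ and its ancestors.

**Failure is unlikely.** Put $R=r^3$. Condition on arbitrary values of the variables attached at least $R+r$ levels above $x$. We show that $x$ fails with negligible probability.

Fix $v\in W_x$. Split $(N(v)\cap Z_x)\setminus Z$ into $N_0$, the vertices in pieces at least $R$ levels above $x$, and the rest $N_1$.

The colours on $N_0$ are determined by the variables at least $R$ levels above $x$. Given these, each colour is assigned to $x$ independently, with probability at least
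$$(1-\theta^{R-r})\theta^r/r\ge1/r-O(r^{-2}).$$
So w.o.p. at least $(|L(v)|-|N_0|)/r-O(t/r^2)$ colours of $L(v)$ are assigned to $x$ and unused on $N_0$. In this part of the proof, the constants implied by $O(\cdot)$ are absolute.

Now let $y$ be the ancestor $j$ levels above $x$. Given the variables at $y$ and above, each colour used on $N_1\cap V_y$ has label $\ell(x)$ at $x$ independently, with probability
$$\kappa_j=\theta^j\,\mathbf 1_{r\mid j}+(1-\theta^j)/r .$$
So w.o.p. at most $\kappa_j|N_1\cap V_y|+o(t)$ of these colours do. Only boundedly many $j$ are relevant.

Each vertex of $N_1$ independently chooses its $j$ from $r-1$ consecutive integers, starting at some $j_0$. Over that interval,
$$\sum_j\kappa_j\le\theta^{j_0}+1-\theta^{j_0+r}\le1+1/r .$$
Hence w.o.p. at most $|N_1|/r+O(t/r^2)$ colours used on $N_1$ are assigned to $x$.

Combining the two estimates, w.o.p. every $v\in W_x$ satisfies
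$$|L_x(v)|\ge\frac{(5/2+\varepsilon)t-d_{Z_x}(v)}r-O(t/r^2)\ge\Big(1+\frac\varepsilon5\Big)\frac{5t/2-d_{Z_x}(v)}{r-1}.$$
Since $V_x$ is independent of $L_x$, Lemma 8 shows that $x$ fails with negligible probability.

**Avoiding all failures.** Let $M=t^{O(1)}$ bound the number of descendants of a node within $R+r$ levels, including itself. Fix the variables node by node from the top. By Markov's inequality, at each node we can choose their values so that the conditional failure probability of each of these descendants grows by a factor at most $2M$.

At the end, the conditional failure probability of any node is at most $(2M)^{R+r}$ times a negligible quantity. It is therefore less than $1$, and hence $0$. So $G[V]$ is $L$-colourable, a contradiction. ∎

## 8. Proof of Theorem 1

Call a connected nonplanar subgraph with at most $t^{12}$ vertices a *hub*.

**Lemma 10.** *A $K_t$-minor-free graph $H$ with no hub is $13$-colourable.*

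*Proof.* The hypothesis passes to subgraphs, so it suffices to show that $H$ has at most $6n$ edges, where $n=|V(H)|$. By (T2), deleting a set $X$ of at most $n/t^4$ vertices leaves components of order at most $t^{12}$. So $H-X$ is planar and has at most $3n$ edges.

Go through the vertices outside $X$, using each to link a new pair of $X$ when possible. The linked pairs form a minor of $H$ on $X$. By (T1) it has at most $D|X|$ edges and $D^2|X|$ triangles.

An unused vertex with at least three neighbours in $X$ is adjacent to all of one of these triangles. Since $H$ contains no $K_{3,3}$, there are at most $2D^2|X|$ such vertices.

Let $X'$ consist of $X$ and all vertices with at least three neighbours in $X$. Then $|X'|\le4D^2|X|$, so $X'$ spans at most $4D^3|X|\le n$ edges. At most $2n$ further edges meet $X$. ∎

Fix $0<\varepsilon<1$, and put $k=\lceil(5/2+\varepsilon)t\rceil+16$. Suppose $G$ is a smallest $K_t$-minor-free graph that is not $k$-colourable.

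Choose a minimal nonempty set $U\subseteq V(G)$ for which $N(U)=Z\cup E$, with $(U,Z)$ rooted and $|E|\le3$. Such a set exists, since $V(G)$ qualifies. Take a maximal family $\mathcal H$ of disjoint hubs in $G[U]$, and let $V$ be the union of their vertex sets. By Lemma 10, $G[U\setminus V]$ is $13$-colourable.

**Claim.** *$G[V]$ has treewidth at most $t^K$, for an absolute constant $K$.*

Suppose not. Apply (T3) with $H=G[U]$ and $H_0=G[V]$, taking $r$ to be a sufficiently large fixed power of $t$. Call the components of $H[Q\setminus Q_0]$ *pendant*.

Each pendant component has at most three neighbours in $G$ outside $S=A\cup N(U)$. By Lemma 3 and the minimality of $U$, there are at most $|S|^2$ pendant components.

Let $Y$ consist of $A$ and the neighbours in $H$ of the pendant components. Together with the hubs of $\mathcal H$ that meet it, $Y$ occupies $t^{O(1)}$ vertices, independently of $r$. So $W$ has a $t^{13}$-subwall $W'$ avoiding these vertices and the outer cycle of $W$.

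Four disjoint paths of $W$ join $W'$ to pegs, so $W'$ is not inside a pendant component. Since it avoids $Y$, it lies in $H[Q_0]$.

The boundary of the disc lies in one face of the drawing of $W'$. A wall is a subdivision of a $3$-connected planar graph, so this face is bounded by a brick or by the outer cycle of $W'$. Hence some vertex $v$ of $W'$ is separated from the boundary by more than $t^{12}$ disjoint cycles.

The hub of $\mathcal H$ containing $v$ avoids $Y$, so it can leave $Q_0$ only through $P\cap Q$. It has too few vertices to reach $P\cap Q$. It therefore lies in the planar graph $H[Q_0]$, a contradiction. This proves the claim.

Now colour $G-U$ with $k$ colours, by minimality. Since $|N(U)|\le t+2$, we can choose $13$ colours unused on $N(U)$, and colour $U\setminus V$ with them.

For each $v\in V$, forbid these $13$ colours, the colours on $E$, and the colours of its neighbours in $Z$. At least $(5/2+\varepsilon)t-d_Z(v)$ colours remain. Theorem 9 completes a $k$-colouring of $G$, a contradiction. As $\varepsilon$ was arbitrary, Theorem 1 follows. ∎
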